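\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}} \nc{\Sph}{\on{Sph}} \nc{\IC}{\on{IC}} \nc{\Gr}{\on{Gr}}
\nc{\Hom}{\on{Hom}} \nc{\RHom}{\on{RHom}} \nc{\End}{\on{End}} \nc{\Sym}{\on{Sym}}
\nc{\supp}{\on{supp}} \nc{\Kos}{\on{Kos}} \nc{\Tel}{\on{Tel}} \nc{\id}{\on{id}}
\nc{\Dmod}{\mathfrak D} \nc{\Gch}{\check G} \nc{\gch}{\check{\mathfrak g}}
\nc{\g}{\mathfrak g} \nc{\h}{\mathfrak h} \nc{\Nch}{\check{\mathcal N}}
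\nc{\bO}{\mathbf O} \nc{\one}{\mathbf 1} \nc{\CC}{\mathbb C} \nc{\EE}{\mathbb E} \nc{\DD}{\mathbb D}
\nc{\B}{\mathcal B} \nc{\F}{\mathcal F} \nc{\K}{\mathcal K} \nc{\LL}{\mathcal L}
\nc{\Per}{\mathcal P} \nc{\Q}{\mathcal Q} \nc{\R}{\mathcal R} \nc{\T}{\mathcal T}
\nc{\U}{\mathcal U} \nc{\W}{\mathcal W} \nc{\Y}{\mathcal Y} \nc{\Z}{\mathcal Z}
\nc{\GIT}{/\!/} \nc{\la}{\langle} \nc{\ra}{\rangle}

\begin{document}

\title{On the Arthur type of period sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate period sheaves in the Arthur filtration of the category of D-modules on $\Bun_G$. Let $Y$ be a smooth affine $G$-variety, spherical or not, and let $\bO_Y$ be the nilpotent orbit of $\gch$ which is principal in the dual of the Levi subgroup $L(Y)$. We prove that the $*$-period sheaf of $Y$ lies in the single layer indexed by $\bO_Y$, and that $\bO_Y$ is the smallest orbit contributing to the $!$-period sheaf. In particular, the $*$-period sheaf is tempered if $T^*Y$ has abelian generic stabilizer, and anti-tempered otherwise. The proof extends the t-structure method by which Beraldo proved the geometric Ramanujan conjecture.
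\end{abstract}

\maketitle

\section{Introduction}

\ssec{Period sheaves and the Arthur filtration}

Throughout, $G$ is a connected reductive group over $\CC$ and $X$ is a smooth connected projective curve. We write $\Dmod(\Bun_G)$ for the DG category of D-modules on the stack of $G$-bundles on $X$.

\sssec{}

Let $Y$ be a smooth connected affine $G$-variety. Let $\Y$ be the stack of $G$-bundles equipped with a section of the associated $Y$-bundle. The projection $\pi:\Y\to\Bun_G$ is affine and of finite type. Following \cite{BZSV}, the two \emph{period sheaves} of $Y$ are
$$
\Per^*_Y:=\pi_*(\omega_\Y),\qquad \Per^!_Y:=\pi_!(\CC_\Y).
$$
They are Verdier dual to each other. For $Y=G/H$ we have $\Y=\Bun_H$, and pairing with a period sheaf is the geometric form of integrating an automorphic function over $H$.

\sssec{}

By \cite{AG}, the category $\Dmod(\Bun_G)$ is filtered by the closed invariant subsets of the nilpotent cone $\Nch\subset\gch$; see \cite{GLR} for the arithmetic role of this filtration. Each object $\F$ therefore has an \emph{Arthur support} $\supp(\F)$, which is the set of nilpotent orbits whose layer in $\F$ is nonzero. The definition is recalled in Section \ref{ssec:satake}. An object is tempered if its support is contained in $\{0\}$, and anti-tempered if its support does not contain $0$.

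\sssec{}

Let $L(Y)$ be a Levi factor of the parabolic subgroup that stabilizes a generic Borel orbit in $Y$. Let $\bO_Y\subset\gch$ be the orbit of a principal nilpotent element of the dual Levi subalgebra.

For spherical $Y$, this is the \emph{Arthur $SL_2$ of $Y$}. Sakellaridis and Venkatesh conjecture that it governs the whole spectrum of $L^2(Y)$ \cite{SV}, and it is part of the dual Hamiltonian space of \cite{BZSV}. The corresponding problem in the geometric theory is to prove that the period sheaves of $Y$ have Arthur type $\bO_Y$. We solve it for every smooth affine $Y$.

\begin{mainthm}\label{main:star}
We have $\supp(\Per^*_Y)=\{\bO_Y\}$.
\end{mainthm}

\begin{mainthm}\label{main:shriek}
The orbit $\bO_Y$ belongs to $\supp(\Per^!_Y)$, and it lies in the closure of every orbit of $\supp(\Per^!_Y)$.
\end{mainthm}

\sssec{}

Theorem \ref{main:shriek} is what relative Langlands duality leads one to expect for spherical $Y$; compare \cite[\S7.5.9]{BZSV}. Theorem \ref{main:star} says more: passing from $!$ to $*$ removes all the other orbits, just as the $L^2$ condition is expected to do classically. We have not seen this statement in the literature, even as a conjecture.

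\ssec{Consequences and examples}

The generic stabilizer of $G$ on $T^*Y$ lies between $L(Y)$ and its derived group (Section \ref{ssec:cotangent}). Hence it is abelian exactly when $\bO_Y=0$, and we obtain:

\begin{cor}\label{cor:intro}
\begin{enumerate}
\item The object $\Per_Y^*$ is tempered if and only if $T^*Y$ has abelian generic stabilizer. Otherwise both period sheaves are anti-tempered.
\item Let $Z\subset\Nch$ be closed and invariant, with $\bO_Y\not\subset Z$. If $\supp(\F)\subset Z$, then
$$\RHom(\F,\Per_Y^*)=\RHom(\F,\Per_Y^!)=0.$$
\end{enumerate}
\end{cor}

For holonomic $\F$, the first space is dual to the period $R\Gamma_c(\Y,\pi^*\F)$. Cuspidal D-modules are tempered by \cite{Be2}, so their $Y$-periods vanish whenever $L(Y)$ is not a torus.

\begin{example}
For $GL_{2n}/Sp_{2n}$, the orbit $\bO_Y$ has Jordan type $(2^n)$. For $GL_{p+q}/(GL_p\times GL_q)$ with $p<q$, the type is $(q-p,1^{2p})$. For $GL_n$ acting on $(\CC^n)^{\oplus k}$ with $k<n$, which is not spherical once $k\geq2$, the type is $(n-k,1^k)$.
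\end{example}

\begin{rem}\label{rem:twist}
Every smooth affine spherical variety has the form $G\times^HN$, with $H$ reductive and $N$ a representation of $H$. For varieties of this form, the normalizations of \cite{BZSV} twist the section of $N$ by a line bundle. Our proofs allow an arbitrary twist of this kind. We do not treat periods twisted by a Whittaker character, nor non-polarized ones. We also do not identify the Langlands transform of $\Per^!_Y$ with an $L$-sheaf.
\end{rem}

\ssec{Earlier work}

\sssec{}

The closest results are due to Beraldo and concern two extreme cases. For a group acting on itself from both sides, $\Per_Y^*$ is the diagonal pushforward of the dualizing sheaf. Its temperedness is the main step in \cite{Be2}. For $Y$ a point, $\Per_Y^*=\omega_{\Bun_G}$, which is shown in \cite{Be1} to be anti-tempered for non-abelian $G$. F{\ae}rgeman and Raskin \cite{FR} relate anti-temperedness to irregular singular support.

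\sssec{}

On the loop space of a spherical variety, Gaitsgory and Nadler \cite{GN} found the cohomological shift attached to $L(Y)$. For symmetric varieties, Chen and Nadler showed that the local Hecke action is t-exact exactly in the quasi-split case \cite[Theorem 13.1]{CN}. Particular periods are studied in \cite{FW,CW,CDMN}. For $Y=G/H$, Corollary \ref{cor:intro}(1) is the geometric analogue of the criterion of Benoist and Kobayashi for the temperedness of $L^2(G/H)$ \cite[Theorem 1.2]{BK}.

\ssec{The t-structure estimates}

\sssec{}

The idea we take from \cite{Be2} is the following. Hecke translates of the diagonal are pushforwards along an ind-affine map, so Artin vanishing bounds their degrees independently of the coweight. The anti-tempered part of the spherical category is infinitely connective, while $\Dmod(\Bun_G)$ has no nonzero infinitely connective object. Hence the anti-tempered part acts on the diagonal by zero.

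\sssec{}

For general $Y$ there is still an ind-affine stack, that of sections with a pole, but the degrees now grow with the coweight. We show that the rate of growth bounds the Arthur support. Let $h_\bO$ be the dominant neutral element of an orbit $\bO$, and put $h_Y:=h_{\bO_Y}$. The basic estimate is
$$
\IC_\lambda\star\Per_Y^*\in\Dmod(\Bun_G)^{\leq |h_Y||\lambda|+\mathrm{const}},
$$
and it gives $|h_\bO|\leq|h_Y|$ for every $\bO$ in the support. The estimate is sharp when $\lambda$ is proportional to $h_Y$. For such $\lambda$, the hard Lefschetz theorem gives $\la h_\bO,\lambda\ra\geq|h_Y||\lambda|$. The Cauchy--Schwarz inequality then forces $h_\bO=h_Y$.

\ssec{Structure of the paper}

Section \ref{sec:supports} converts t-structure estimates into bounds on Arthur supports. Section \ref{sec:weights} contains an inequality for weights, which Section \ref{sec:estimates} uses to prove the two estimates. The main theorems are deduced in Section \ref{sec:proofs}.

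\ssec{Notations}

Let $\Lambda$ be the coweight lattice of $G$, and fix a rational Weyl-invariant inner product on it. This gives a norm to every weight and to every cocharacter of $G$. The dominant conjugate of a cocharacter $\mu$ is $\mu^+$. For dominant $\lambda$ we put $\lambda^*:=(-\lambda)^+$ and $d_\lambda:=\la2\rho_G,\lambda\ra=\dim\Gr^\lambda$. The element $h_\bO$ is a weight of $G$ and determines $\bO$. In particular, $h_Y$ is the dominant conjugate of $2\rho_{L(Y)}$.

The symbol $\Dmod^{\leq t}$ refers to the usual t-structure on D-modules. Pushforward along an affine map is right t-exact, and $\bigcap_t\Dmod(\Bun_G)^{\leq t}=0$; see \cite[\S2.1]{Be2}. For regular holonomic objects we use the language of constructible sheaves, in which this t-structure is the perverse one.

\section{Arthur supports}\label{sec:supports}

\ssec{Derived Satake}\label{ssec:satake}

\sssec{}

Let $A:=\Sym(\gch[-2])$, and let $\Q$ be the symmetric monoidal DG category of $\Gch$-equivariant $A$-modules. We identify $\gch^*$ with $\gch$, so that $A$ is the ring of functions on $\gch$, regraded.

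The derived Satake theorem \cite{BF}, \cite[\S12]{AG} provides a continuous monoidal functor $\Q\to\Sph_G$ to the spherical category. It sends $V\otimes A$ to $\IC_V$, it is fully faithful on compact objects, and it kills the modules localized away from $\Nch$. Fix any point $x\in X$. Through the Hecke action at $x$, the category $\Q$ acts on $\Dmod(\Bun_G)$. We denote this action by $\star$.

\sssec{}

A closed invariant cone $Z\subset\gch$ with complement $U$ has a local cohomology triangle $\one_Z\to A\to\one_U$ in $\Q$; see \cite{BIK}. For a nilpotent orbit $\bO$, let $\one_\bO$ be the tensor product of $\one_{\overline\bO}$ with the localization of $A$ away from $\overline\bO\smallsetminus\bO$. We define
$$
\supp(\F):=\{\bO\mid\one_\bO\star\F\neq0\}.
$$
The object $\F$ is a finite iterated extension of the objects $\one_\bO\star\F$, so $\supp(\F)$ is empty only if $\F=0$. The objects with support in a closed set $Z$ form the corresponding step of the Arthur filtration. Its right orthogonal consists of the objects with $\one_Z\star\F=0$, that is, those whose support avoids $Z$.

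\ssec{Covariants}

\sssec{}

Let $M$ be a finite-dimensional representation of $\Gch$. A morphism $f:A\to M\otimes A[2k]$ in $\Q$ is the same as a \emph{covariant of degree $k$}, that is, an equivariant polynomial map $\gch\to M$ homogeneous of degree $k$. We attach two objects of $\Q$ to it. The first is the telescope
$$
\Tel(f):=\on{colim}\bigl(A\to M\otimes A[2k]\to M^{\otimes2}\otimes A[4k]\to\cdots\bigr),
$$
whose transition maps are $\id\otimes f$. The second is the Koszul complex $\Kos(f)$ of the map $M^*\otimes A[-2k]\to A$. It is a finite extension of shifts of the objects $\wedge^iM^*\otimes A$. The morphism $\Kos(f)\otimes f$ is zero, by the usual Koszul homotopy, which is equivariant.

\begin{lem}\label{lem:covariant}
Let $\F\in\Dmod(\Bun_G)$ and $\bO\in\supp(\F)$.
\begin{enumerate}
\item If $\Tel(f)\star\F=0$, then $f$ vanishes on $\bO$.
\item If $\Kos(f)\star\F=0$, then $f$ does not vanish on $\bO$.
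\end{enumerate}
\end{lem}

\begin{proof}
Let $\T$ be the category of non-equivariant $A$-modules $C$ whose coinduction $\mathcal O(\Gch)\otimes C\in\Q$ kills $\F$. It is closed under shifts, cones, retracts and colimits, and hence under tensoring with any $A$-module. If $C$ is equivariant, its coinduction is a sum of objects $V\otimes C$, one of which is $C$. So an object of $\Q$ lies in $\T$ exactly when it kills $\F$.

Let $f_1,\dots,f_n\in A$ be the coordinates of $f$, let $Z$ be their zero locus, and let $U$ be its complement.

(1) Over $A[f_i^{-1}]$, the morphism $f$ has a retraction. Its tensor powers exhibit $A[f_i^{-1}]$ as a retract of $\Tel(f)\otimes A[f_i^{-1}]$, so $A[f_i^{-1}]\in\T$. The \v Cech complex then gives $\one_U\in\T$. If $\bO\subset U$, we get $\one_\bO=\one_\bO\otimes\one_U\in\T$, a contradiction.

(2) The module $\one_Z$ is a colimit of shifted Koszul complexes on powers of the $f_i$. Each of these is a finite extension of shifts of $\Kos(f)$, so $\one_Z\in\T$. If $\bO\subset Z$, we get $\one_\bO\in\T$, a contradiction.
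\end{proof}

\ssec{Two criteria}

The first criterion, in the case $r=0$, is the mechanism of \cite{Be2}.

\begin{prop}\label{prop:upper}
Let $r\geq0$ and $c$ be real numbers. Suppose that $\IC_\lambda\star\F\in\Dmod(\Bun_G)^{\leq r|\lambda|+c}$ for all dominant $\lambda$. Then $|h_\bO|\leq r$ for all $\bO\in\supp(\F)$.
\end{prop}

\begin{proof}
Suppose that $|h_\bO|>r$. Choose a nonzero dominant $\lambda$ proportional to $h_\bO$ under the inner product, and put $k:=\la h_\bO,\lambda\ra$. Then $k>r|\lambda|$.

Let $M:=\End(V_\lambda)$, and let $f$ send $e\in\gch$ to the $k$-th power of its action on $V_\lambda$. Since $k$ is the top weight of $h_\bO$ on $V_\lambda$, the covariant $f$ does not vanish on $\bO$.

All weights of $M^{\otimes n}$ have norm at most $2n|\lambda|$. So the $n$-th term of the telescope computing $\Tel(f)\star\F$ lies in degrees $\leq2n(r|\lambda|-k)+c$. This bound tends to $-\infty$. Hence $\Tel(f)\star\F$ is infinitely connective, and therefore zero. This contradicts Lemma \ref{lem:covariant}(1).
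\end{proof}

\begin{prop}\label{prop:lower}
Let $\F$ be holonomic and bounded on quasi-compact open substacks. Let $m>0$, and let $\zeta:\IC_\lambda\to\IC_\lambda[2m]$ be a morphism in $\Sph_G$. Suppose that over each quasi-compact open $\U\subset\Bun_G$ there are morphisms $a,b$ for which the composition
$$
\F\xrightarrow{\ a\ }\IC_\lambda\star\F[-m]\xrightarrow{\ \zeta\ }\IC_\lambda\star\F[m]\xrightarrow{\ b\ }\F
$$
is the identity. Then $\la h_\bO,\lambda\ra\geq m$ for all $\bO\in\supp(\F)$.
\end{prop}

\begin{proof}
We first show that, for a given $\U$, the morphisms $a$ and $b$ can be chosen to extend to $\Bun_G$. Exhaust $\Bun_G$ by quasi-compact opens $\U=\U_0\subset\U_1\subset\cdots$. The relevant Hom spaces over the $\U_i$ are finite-dimensional, so they form Mittag-Leffler systems. Global morphisms surject onto their inverse limits. Hence, for large $i$, the restriction to $\U$ of any morphism over $\U_i$ extends globally. We apply this to the pair $(a,b)$ given over $\U_i$.

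Let $u:\one\to\IC_\lambda\star\IC_{\lambda^*}$ be the unit of duality, and put $f:=(\zeta\star\id)\circ u$. This is a covariant of degree $m$ with values in $\End(V_\lambda)$. By duality, a global $a$ can be written as $(\IC_\lambda\star a')\circ(u\star\F)$ for some $a':\IC_{\lambda^*}\star\F\to\F[-m]$. By naturality of $\zeta$, the endomorphism $\theta:=b\circ\zeta\circ a$ of $\F$ equals
$$
b\circ(\IC_\lambda\star a')\circ(f\star\F).
$$
Since $\Kos(f)\otimes f=0$, we get $\Kos(f)\star\theta=0$.

The image of $\Kos(f)$ in $\Sph_G$ is supported on finitely many Schubert varieties. Given a quasi-compact open $\U'$, take $\U$ to contain all bundles related to $\U'$ by modifications of these types. As $\theta$ is the identity over $\U$, the morphism $\Kos(f)\star\theta$ is the identity over $\U'$. Thus $\Kos(f)\star\F=0$.

By Lemma \ref{lem:covariant}(2), $f(e)\neq0$ for $e\in\bO\in\supp(\F)$. Choose $e$ of weight $2$ for $h_\bO$. Then $f(e)$ has weight $2m$. The top weight of $h_\bO$ on $\End(V_\lambda)$ is $2\la h_\bO,\lambda\ra$, and the claim follows.
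\end{proof}

\section{An inequality for weights}\label{sec:weights}

\ssec{Orthogonal representations}

\sssec{}

Let $H\subset G$ be a reductive subgroup, possibly disconnected. For a representation $M$ of $H$ and a real cocharacter $\mu$ of a maximal torus of $H$, put
$$
\varrho_M(\mu):=\tfrac12\sum_\chi|\la\chi,\mu\ra|,
$$
where $\chi$ runs over the weights of $M$ with multiplicity. A representation is \emph{orthogonal} if it has an invariant nondegenerate quadratic form. Equivalently, it is self-dual and its symplectic irreducible constituents have even multiplicity. So the quotient of an orthogonal representation by an orthogonal subrepresentation is orthogonal.

\begin{prop}\label{prop:weights}
Let $\EE$ be an orthogonal representation of $H$ with reductive generic stabilizer $S$. Put $\Delta:=\varrho_\h-\varrho_\EE$. Then
$$\Delta(\mu)\leq|2\rho_S|\,|\mu|\qquad\text{for all }\mu.$$
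Equality holds for the real cocharacter of $S$ dual to $2\rho_S$.
\end{prop}

For abelian $S$, Benoist and Kobayashi proved this when $\EE=\g/\h$ and conjectured it in general \cite[Theorem 1.6, Conjecture 2.10]{BK}. For us it is a tool. We include a proof for completeness and make no claim of priority. The use of an optimal cocharacter goes back to Kempf \cite{Ke}.

\begin{proof}
Since $H\cdot\EE^S$ is dense in $\EE$, the group $S$ acts trivially on $\EE/\h w$ for generic $w\in\EE^S$. Hence $\Delta=\varrho_{\mathfrak s}$ on cocharacters of $S$. This gives the last assertion.

We prove the inequality by induction on $\dim H$. We may assume that $H$ is connected and that $\EE^H=0$. Let $r$ be the maximum of $\Delta$ on the unit sphere, attained at $\mu$. We may assume that $r>0$.

\medskip
\emph{Case 1: some weight of $\EE$ vanishes on $\mu$.} Let $T'$ be the smallest subtorus having $\mu$ as a real cocharacter. The quadratic form is nondegenerate on $\EE^{T'}\neq0$. So $\EE^{T'}$ contains a non-isotropic vector $w$ whose orbit under $Z_H(T')$ is closed. By Luna's criterion \cite{Lu2}, the orbit $Hw$ is closed too.

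The stabilizer $H_w$ is therefore reductive. It contains $T'$, and it has smaller dimension than $H$. The slice representation $\EE/\h w$ of $H_w$ is orthogonal, and it has generic stabilizer $S$ by the slice theorem \cite{Lu1}. Its function $\Delta$ is the restriction of ours, because $\h w\simeq\h/\h_w$. By induction, $r=\Delta(\mu)\leq|2\rho_S|$.

\medskip
\emph{Case 2: no weight of $\EE$ vanishes on $\mu$.} We show that $\EE=0$. Then $S=H$ and the inequality is clear.

Choose positive roots for which $\mu$ is dominant. Let $\EE_+$ be the sum of the weight spaces positive on $\mu$, and let $d$ be the sum of its weights. For $\mu'$ near $\mu$ we have $\varrho_\EE(\mu')=\la d,\mu'\ra$ and $\varrho_\h(\mu')\geq\la2\rho_H,\mu'\ra$, with equality at $\mu$. So the function $r|\mu'|-\la2\rho_H-d,\mu'\ra$ has a local minimum at $\mu$. Differentiating gives
\begin{equation}\label{eqn:gradient}
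2\rho_H-d=r\,(\mu,-).
\end{equation}

Let $\alpha$ be a simple root and $L_\alpha$ the corresponding Levi subgroup of semisimple rank one. By \eqref{eqn:gradient},
$$n_\alpha:=\la d,\check\alpha\ra=2-r(\mu,\check\alpha).$$
If $\la\alpha,\mu\ra=0$, this gives $n_\alpha=2$. But then $\EE_+$ is stable under $L_\alpha$, so $n_\alpha=0$. Hence $\la\alpha,\mu\ra>0$, and $n_\alpha<2$.

Decompose $\EE$ into irreducible $L_\alpha$-modules. A summand of dimension $l$ meets $\EE_+$ in its $j$ highest weight lines, for some $j$, and contributes $j(l-j)\geq0$ to $n_\alpha$. Its dual contributes the same amount. A self-dual summand has even dimension, since it has no zero weight. It is thus symplectic and occurs with even multiplicity. So $n_\alpha$ is even and nonnegative, and therefore zero.

It follows that $d$ is orthogonal to all roots. Pairing \eqref{eqn:gradient} with $d$ gives $-|d|^2=r\la d,\mu\ra\geq0$. Hence $\la d,\mu\ra=0$, so $\EE_+=0$ and $\EE=0$.
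\end{proof}

\ssec{Cotangent bundles}\label{ssec:cotangent}

\sssec{}

We use the following theorem of Knop; see \cite[\S8]{Kn} and \cite[\S8]{Ti}. For a smooth connected affine $G$-variety $Y$, the generic stabilizer $S$ of $T^*Y$ satisfies, up to conjugation,
$$[L(Y),L(Y)]\subset S\subset L(Y).$$

For $Y=G\times^HN$ we have $T^*Y=G\times^H\EE$, where $\EE:=(\g/\h)^*\oplus N\oplus N^*$ is orthogonal. From now on,
$$
\Delta=\varrho_\h-\varrho_\EE=2\varrho_\h-2\varrho_N-\varrho_\g.
$$
Up to normalization, this is the function in the monopole formula of \cite{BFN}. The vectors dual to $2\rho_S$ and to $2\rho_{L(Y)}$ coincide, since both lie in the span of the coroots of $L(Y)$. Proposition \ref{prop:weights} therefore gives:

\begin{cor}\label{cor:weights}
We have $\Delta(\mu)\leq|h_Y||\mu|$ for all $\mu$. If $h_Y\neq0$, equality holds for some $\mu_0$ in the coroot lattice of $H^\circ$ such that $\mu_0^+$ is a positive multiple of the vector dual to $h_Y$.
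\end{cor}

\section{The t-structure estimates}\label{sec:estimates}

\ssec{Sections with a pole}

\sssec{}

In this section $Y=G\times^HN$. Fix a line bundle $\LL$ on $X$ and a connected component $\B$ of $\Bun_H$. We now let $\Y$ denote the stack of pairs $(E,s)$ with $E\in\B$ and $s\in H^0(X,N_E\otimes\LL)$. Put
$$
v:=\dim\Bun_H+\chi(X,N_E\otimes\LL),\qquad\Per:=\pi_*(\omega_\Y)[-v].
$$

\sssec{}

Let $\mathbb G_m$ act on $Y$ by scaling $N$. A $G$-bundle, together with $\LL$, determines a $Y$-bundle on $X$. Let $\W$ classify $G$-bundles with a section of this $Y$-bundle over $X-x$. Such a section amounts to an $H$-reduction $E$ over $X-x$ and a section $s$ of $N_E\otimes\LL$ there.

The projection $p:\W\to\Bun_G$ is ind-affine. Indeed, embed $Y$ as a closed subvariety of a representation of $G\times\mathbb G_m$. The sections with a pole of bounded order form a closed substack of $\W$ which is affine and of finite type over $\Bun_G$. Every object below is supported on such a substack.

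\sssec{}

For dominant $\lambda$, let $\Z_\lambda$ classify a point of $\Y$ together with a modification of its $G$-bundle at $x$, of type $\leq\lambda$. Let $\Z^\nu\subset\Z_\lambda$ be the stratum where the type is $\nu$. Transporting the section to the modified bundle defines a map
$$q:\Z_\lambda\longrightarrow\W.$$
Regularity of a section at $x$ is a closed condition. So $\Z_\lambda$ is closed in the pullback to $\W$ of the bounded Hecke stack, and $q$ is projective. For $\lambda=0$ it is a closed embedding $\Y\hookrightarrow\W$.

Smooth-locally on $\Y$, the stack $\Z_\lambda$ is the product of $\Y$ with $\overline{\Gr}{}^\lambda$. Let $\K_\lambda$ be the twisted product of $\omega_\Y[-v]$ and $\IC_\lambda$. Put $K_\lambda:=q_*\K_\lambda$ and $\delta:=K_0$. Base change gives
\begin{equation}\label{eqn:hecke}
\IC_\lambda\star\Per\simeq p_*K_\lambda.
\end{equation}

\sssec{}

The stack $\Y$ may be singular, and we remedy this by enlarging $\LL$. Fix $z\in X-x$ and $n\geq0$. We decorate with a tilde the objects attached to $\LL(nz)$.

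The map $\iota:\W\to\widetilde\W$ is the zero locus of the section $s|_{nz}$ of a vector bundle of rank $c=n\dim N$. Hence $\iota^![c]$ is right t-exact. Moreover $\Z_\lambda=\W\times_{\widetilde\W}\widetilde\Z_\lambda$ and $\widetilde v=v+c$. By base change,
\begin{equation}\label{eqn:twist}
K_\lambda\simeq\iota^!\widetilde K_\lambda[c].
\end{equation}

\ssec{A dimension count}

\sssec{}

Fix $\lambda$ and a quasi-compact open $\U\subset\Bun_G$. Choose a quasi-compact open $\U'\supset\U$ containing every bundle which has a modification of type $\leq\lambda$ in $\U$. Choose an integer $j\geq0$ such that $|\la\chi,\mu\ra|\leq j$ for all weights $\chi$ of $N$ and all $|\mu|\leq2|\lambda|$.

Call $\LL$ \emph{adapted} to $(\U,\lambda)$ if $H^1(X,N_E\otimes\LL(-jx))=0$ for all $E\in\B$ lying over $\U'$. These $E$ form a bounded family, so $\LL(nz)$ is adapted for large $n$. If $\LL$ is adapted, then over $\U'$ the stack $\Y$ is a vector bundle on an open substack of $\B$. It is thus empty, or smooth and irreducible of dimension $v$.

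\sssec{}

For a cocharacter $\mu$ of $H$, let $\R^\mu$ classify two points $(E_1,s_1),(E_2,s_2)$ of $\Y$, with $E_1$ over $\U'$, together with a modification $E_1\dashrightarrow E_2$ at $x$ of type $\mu$ that carries $s_1$ to $s_2$.

\begin{lem}\label{lem:dim}
Let $\LL$ be adapted and $|\mu|\leq2|\lambda|$. Then $\R^\mu$ is empty, or smooth of pure dimension
$$v+\tfrac12\bigl(d_{\mu^+}+\Delta(\mu)\bigr).$$
\end{lem}

\begin{proof}
The stack of modifications $E_1\dashrightarrow E_2$ of type $\mu$ is smooth of dimension $\dim\Bun_H+\varrho_\h(\mu)$. Over it, $\R^\mu$ parametrizes sections of $(N_{E_1}\cap N_{E_2})\otimes\LL$. This bundle contains $N_{E_1}\otimes\LL(-jx)$ with torsion quotient, so its $H^1$ vanishes.

As $E_1$ and $E_2$ both lie in $\B$, the weights of $N$ sum to zero on $\mu$. Hence $N_{E_1}\cap N_{E_2}$ has colength $\varrho_N(\mu)$ in $N_{E_1}$. The dimension is therefore $v+\varrho_\h(\mu)-\varrho_N(\mu)$. Finally, $\varrho_\g(\mu)=d_{\mu^+}$.
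\end{proof}

\ssec{The upper estimate}

\begin{thm}\label{thm:amplitude}
For every $\LL$ and every dominant $\lambda$, we have $K_\lambda\in\Dmod(\W)^{\leq|h_Y||\lambda|}$.
\end{thm}

\begin{proof}
We work over a quasi-compact open $\U$. By \eqref{eqn:twist}, we may assume that $\LL$ is adapted. Then $\Z^\nu$ is smooth of dimension $v+d_\nu$, and $\K_\lambda$ is the intersection complex of $\Z_\lambda$. It is a finite extension of $!$-extensions from the strata $\Z^\nu$ of local systems placed in degrees $\leq-\dim\Z^\nu$. Since $|\nu|\leq|\lambda|$, it suffices to prove that
\begin{equation}\label{eqn:stratum}
(q|_{\Z^\nu})_!\,\mathcal E[\dim\Z^\nu]\in\Dmod(\W)^{\leq|h_Y||\nu|}
\end{equation}
for every local system $\mathcal E$ on $\Z^\nu$. We do this by bounding the defect of semismallness, as in \cite{dCM}.

A point of $\Z^\nu\times_\W\Z^\nu$ consists of a point of some $\R^\mu$ and a $G$-bundle in relative position $\nu$ with respect to both $E_1$ and $E_2$. Such $G$-bundles form a fibre of the convolution map for $(\nu,\nu^*)$. This fibre is empty unless $\mu^+\leq\nu+\nu^*$, in which case $|\mu|\leq2|\nu|$. By semismallness of convolution \cite{MV}, it has dimension at most $d_\nu-\frac12d_{\mu^+}$. Lemma \ref{lem:dim} and Corollary \ref{cor:weights} now give
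$$
\dim(\Z^\nu\times_\W\Z^\nu)\leq v+d_\nu+\tfrac12\max_{|\mu|\leq2|\nu|}\Delta(\mu)\leq\dim\Z^\nu+|h_Y||\nu|.
$$

The complex in \eqref{eqn:stratum} has stalk cohomology in degree $i$ only at points where the fibre of $q|_{\Z^\nu}$ has dimension at least $\frac12(i+\dim\Z^\nu)$. By the last inequality, these points form a locus of dimension at most $|h_Y||\nu|-i$. This is \eqref{eqn:stratum}.
\end{proof}

\ssec{The lower estimate}

\sssec{}

Assume that $h_Y\neq0$, and take $\mu_0$ as in Corollary \ref{cor:weights}. Put
$$\lambda:=\mu_0^+,\qquad m:=\Delta(\mu_0)=|h_Y||\lambda|.$$
Then $m$ is a positive integer. Choose a line bundle on the local Hecke stack which is ample on the fibres of $q$; a determinant line bundle or its inverse will do. Its first Chern class gives a morphism $\xi:\IC_\lambda\to\IC_\lambda[2]$. It also gives a morphism $\xi:K_\lambda\to K_\lambda[2]$, compatibly with \eqref{eqn:hecke} and \eqref{eqn:twist}.

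\begin{thm}\label{thm:lefschetz}
For every $\LL$ and every quasi-compact open $\U\subset\Bun_G$, there are morphisms $a,b$ over $p^{-1}(\U)$ for which the composition
$$
\delta\xrightarrow{\ a\ }K_\lambda[-m]\xrightarrow{\ \xi^m\ }K_\lambda[m]\xrightarrow{\ b\ }\delta
$$
is the identity.
\end{thm}

\begin{proof}
We restrict everything to $\U$. By \eqref{eqn:twist}, we may assume that $\LL$ is adapted. We may also assume that $\Y$ is nonempty over $\U$. Then $\delta$ is a simple perverse sheaf.

\medskip
\emph{Step 1: reduction to the non-vanishing of $\Hom(K_\lambda[m],\delta)$.} After adding a level structure, which is a torsor under a connected group, our stacks become schemes. We may thus apply the decomposition theorem and the relative hard Lefschetz theorem \cite[6.2.5, 6.2.10]{BBD} to $q$. Together with Theorem \ref{thm:amplitude}, they show that $K_\lambda$ lies in perverse degrees $[-m,m]$, that ${}^pH^m(K_\lambda)$ is semisimple, and that the composition
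$$
{}^pH^{-m}(K_\lambda)\to K_\lambda[-m]\xrightarrow{\ \xi^m\ }K_\lambda[m]\to{}^pH^m(K_\lambda)
$$
is an isomorphism. So it suffices to show that $\delta$ is a direct summand of ${}^pH^m(K_\lambda)$. This holds as soon as $\Hom(K_\lambda[m],\delta)\neq0$.

\medskip
\emph{Step 2: reduction to the open stratum.} Let $R:=\Z_\lambda\times_\W\Y$ and $R^\nu:=R\cap\Z^\nu$. By adjunction and proper base change,
$$
\RHom(K_\lambda[m],\delta)=\RHom\bigl(\K_\lambda|_R[m+v],\,\omega_R\bigr).
$$
The stack $R^\nu$ is stratified by open substacks of the $\R^\mu$ with $\mu^+=\nu$. Hence
$$2\dim R^\nu\leq2v+d_\nu+|h_Y||\nu|.$$

Let $\nu<\lambda$. On $R^\nu$, the cohomology sheaves of $\K_\lambda$ lie in degrees $\leq-v-d_\nu-1$, and those of $\omega_{R^\nu}$ lie in degrees $\geq-2\dim R^\nu$. So the contribution of $R^\nu$ to the complex above lies in degrees
$$
\geq2v+d_\nu+m+1-2\dim R^\nu\geq|h_Y|\bigl(|\lambda|-|\nu|\bigr)+1>1.
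$$
Therefore $\Hom(K_\lambda[m],\delta)$ is unchanged when $R$ is replaced by its open substack $R^\lambda$. There $\K_\lambda=\CC[v+d_\lambda]$, and we obtain the Borel--Moore homology group
$$
\Hom(K_\lambda[m],\delta)\simeq H^{\mathrm{BM}}_{2v+d_\lambda+m}(R^\lambda).
$$

\medskip
\emph{Step 3: a top-dimensional component.} Choose $E_2\in\B$ over $\U$, and a modification $E_1\dashrightarrow E_2$ of type $\mu_0$. Since $\mu_0$ lies in the coroot lattice, $E_1$ also lies in $\B$. Taking $s_1=s_2=0$, we see that $R^\lambda$ contains a nonempty open substack of $\R^{\mu_0}$. By Lemma \ref{lem:dim} and the bound in Step 2, $2\dim R^\lambda=2v+d_\lambda+m$. The group above is thus the top Borel--Moore homology of $R^\lambda$, which is nonzero.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\ssec{The case of a homogeneous vector bundle}\label{ssec:bundle}

We first prove Theorem \ref{main:star} for $Y=G\times^HN$, with an arbitrary twist $\LL$.

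\sssec{}

Up to shifts, $\Per_Y^*$ is the direct sum of the objects $\Per$ attached to the components of $\Bun_H$. Fix one of them, and let $\bO\in\supp(\Per)$.

Since $p_*$ is right t-exact, Theorem \ref{thm:amplitude} and \eqref{eqn:hecke} give
$$\IC_\lambda\star\Per\in\Dmod(\Bun_G)^{\leq|h_Y||\lambda|}$$
for all $\lambda$. By Proposition \ref{prop:upper}, $|h_\bO|\leq|h_Y|$. If $h_Y=0$, this shows that $\bO=\bO_Y$.

If $h_Y\neq0$, take $\lambda=\mu_0^+$. Apply $p_*$ to Theorem \ref{thm:lefschetz}, and use Proposition \ref{prop:lower} with $\zeta=\xi^m$. We obtain
$$
|h_Y||\lambda|\leq\la h_\bO,\lambda\ra\leq|h_\bO||\lambda|\leq|h_Y||\lambda|.
$$
So equality holds throughout. Thus $h_\bO$ has the same norm and the same direction as $h_Y$, and $\bO=\bO_Y$.

\sssec{}\label{sssec:nonzero}

It remains to see that $\Per^*_Y\neq0$. Its $!$-fibre at the trivial bundle is the Borel--Moore homology of a nonempty scheme of finite type, which is nonzero. This argument applies to every $Y$.

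\ssec{The general case}

Now let $Y$ be any smooth connected affine $G$-variety, with $\Y$ as in the introduction. By Section \ref{sssec:nonzero}, we only need to prove that $\supp(\Per_Y^*)\subset\{\bO_Y\}$.

\sssec{}

Put $Q:=Y\GIT G$. Every map $X\to Q$ is constant, so we get a map $\Y\to Q$. For a scheme $\Sigma$ of finite type over $Q$, let $\Per_\Sigma$ be the pushforward to $\Bun_G$ of the dualizing sheaf of $\Y\times_Q\Sigma$.

By the slice theorem \cite{Lu1}, each point of $Q$ has a connected affine \'etale neighbourhood $Q'$ of the following kind. There are a variety $Y'=G\times^HN$ and an \'etale map $Q'\to Y'\GIT G$ such that
$$
Y\times_QQ'\simeq Y'\times_{Y'\GIT G}Q'
$$
equivariantly over $Q'$. In particular, $T^*Y$ and $T^*Y'$ have the same generic stabilizer, so $\bO_{Y'}=\bO_Y$.

By noetherian induction, $Q$ has a finite stratification by affine schemes $\Sigma$, each with a finite \'etale cover $\Sigma'$ that lifts to some $Q'$. The object $\Per_Y^*$ is a finite extension of the $\Per_\Sigma$, and $\Per_\Sigma$ is a direct summand of $\Per_{\Sigma'}$.

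\sssec{}

We are reduced to the following situation: $Y=G\times^HN$, the twist $\LL$ is trivial, and we are given a map $\Sigma\to Y\GIT G$ from an affine scheme of finite type. We must show that $\supp(\Per_\Sigma)\subset\{\bO_Y\}$. As before, we treat one component $\B$ at a time.

Evaluation at a point of $X-x$ defines a map $\W\to Y\GIT G$, whose composition with $q$ agrees with the map coming from $\Y$. Let $g:\W\times_{Y\GIT G}\Sigma\to\W$ be the projection, and put $\Phi:=p_*g_*g^!$. By base change,
$$\IC_\lambda\star\Per_\Sigma[-v]\simeq\Phi(K_\lambda).$$
The scheme $\Sigma$ is cut out by finitely many equations in an affine space over $Y\GIT G$. So $g$ is affine, and $g^!$ is right t-exact up to a fixed shift. Hence $\Phi$ is right t-exact up to a shift independent of $\lambda$.

Proposition \ref{prop:upper} allows such a shift. The argument of Section \ref{ssec:bundle} therefore applies with $\Phi$ in place of $p_*$. This completes the proof of Theorem \ref{main:star}.\qed

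\ssec{The $!$-period sheaf}

We now deduce Theorem \ref{main:shriek}.

\sssec{}

Let $Z\subset\Nch$ be closed and invariant, and let $C\in\Q$ be a compact object whose support in $\gch$ is exactly $Z$. For instance, take a tensor product of Koszul complexes of covariants that cut out $Z$. As $A$-modules, $C$ and $\one_Z$ generate the same localizing subcategory \cite{BIK}. By the first paragraph of the proof of Lemma \ref{lem:covariant}, $C\star\F=0$ if and only if $\supp(\F)$ avoids $Z$.

\sssec{}

Hecke functors with bounded support commute with Verdier duality $\DD$, so
$$\DD(C\star\Per_Y^*)\simeq\DD(C)\star\Per_Y^!.$$
By \cite[Lemma 14]{BF}, the object $\DD(C)$ is the $A$-linear dual of $C$, twisted by the Chevalley involution. This involution preserves each nilpotent orbit, because $h_\bO$ is conjugate to $-h_\bO$. So $\DD(C)$ also has support $Z$.

Consequently $\supp(\Per_Y^!)$ meets $Z$ if and only if $\supp(\Per_Y^*)$ does. By Theorem \ref{main:star}, this happens if and only if $\bO_Y\subset Z$.

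Taking $Z=\overline\bO$ with $\bO\in\supp(\Per^!_Y)$ gives $\bO_Y\subset\overline\bO$. Taking $Z=\overline{\bO_Y}$ shows that some orbit of $\supp(\Per_Y^!)$ lies in $\overline{\bO_Y}$, and by the previous sentence that orbit is $\bO_Y$. This proves Theorem \ref{main:shriek}.\qed

\sssec{}

Corollary \ref{cor:intro} follows from the two theorems, Knop's theorem in Section \ref{ssec:cotangent}, and the description of right orthogonals in Section \ref{ssec:satake}.

\begin{thebibliography}{CDMN}

\bibitem[AG]{AG} D.~Arinkin, D.~Gaitsgory, Singular support of coherent sheaves and the geometric Langlands conjecture. Selecta Math. 21 (2015).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, Faisceaux pervers. Ast\'erisque 100 (1982).

\bibitem[Be1]{Be1} D.~Beraldo, Tempered D-modules and Borel--Moore homology vanishing. Invent. Math. 225 (2021).

\bibitem[Be2]{Be2} D.~Beraldo, On the geometric Ramanujan conjecture. arXiv preprint, 2021.

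\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction. Mosc. Math. J. 8 (2008).

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II. Adv. Theor. Math. Phys. 22 (2018).

\bibitem[BIK]{BIK} D.~Benson, S.~Iyengar, H.~Krause, Local cohomology and support for triangulated categories, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008); Stratifying triangulated categories, J. Topol. 4 (2011).

\bibitem[BK]{BK} Y.~Benoist, T.~Kobayashi, Tempered homogeneous spaces III. arXiv:2009.10389.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, Relative Langlands duality. arXiv:2409.04677.

\bibitem[CDMN]{CDMN} T.-H.~Chen, S.~Devalapurkar, M.~Macerato, D.~Nadler, Relative Langlands duality for linear periods. arXiv:2610.31771.

\bibitem[CN]{CN} T.-H.~Chen, D.~Nadler, Real groups, symmetric varieties and Langlands duality. arXiv:2403.13995.

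\bibitem[CW]{CW} K.~Chen, Z.~Wang, Gross--Prasad conjecture in geometric Langlands. arXiv:2610.36377.

\bibitem[dCM]{dCM} M.~de Cataldo, L.~Migliorini, The Hodge theory of algebraic maps. Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, Non-vanishing of geometric Whittaker coefficients for reductive groups. arXiv preprint, 2022.

\bibitem[FW]{FW} T.~Feng, J.~Wang, Geometric Langlands duality for periods. Geom. Funct. Anal. 35 (2025).

\bibitem[GLR]{GLR} D.~Gaitsgory, V.~Lafforgue, S.~Raskin, Tempered vs generic automorphic functions and the canonical filtration on automorphic functions. arXiv:2603.26925.

\bibitem[GN]{GN} D.~Gaitsgory, D.~Nadler, Spherical varieties and Langlands duality. Mosc. Math. J. 10 (2010).

\bibitem[Ke]{Ke} G.~Kempf, Instability in invariant theory. Ann. of Math. 108 (1978).

\bibitem[Kn]{Kn} F.~Knop, Weylgruppe und Momentabbildung. Invent. Math. 99 (1990).

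\bibitem[Lu1]{Lu1} D.~Luna, Slices \'etales. M\'em. Soc. Math. France 33 (1973).

\bibitem[Lu2]{Lu2} D.~Luna, Adh\'erences d'orbite et invariants. Invent. Math. 29 (1975).

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings. Ann. of Math. 166 (2007).

\bibitem[SV]{SV} Y.~Sakellaridis, A.~Venkatesh, Periods and harmonic analysis on spherical varieties. Ast\'erisque 396 (2017).

\bibitem[Ti]{Ti} D.~Timashev, Homogeneous spaces and equivariant embeddings. Springer, 2011.

\end{thebibliography}

\end{document}
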